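\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dl}{\bar\partial_\lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ov}{\overline}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
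\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}_0}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hm}{\dot H^{-\frac12}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[Scattering for Novikov--Veselov]{Scattering for the Novikov--Veselov equation at negative energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the solutions of the Novikov--Veselov equation at a negative energy $E$ which scatter. For a real datum $v_0\in H^s\cap\dot H^{-1/2}(\R^2)$, $s>\frac12$, of arbitrary size, the solution is global and asymptotically free if and only if $E$ lies strictly below the spectrum of $-\Delta+v_0$. The asymptotic states at $t=\pm\infty$ coincide, and every real function in $H^s\cap\dot H^{-1/2}$ is the asymptotic state of exactly one such solution. The data need no pointwise decay, and nothing is assumed about their scattering transform. The proof builds on the phase-independent $\bar\partial$ estimates and the nonlinear Plancherel argument used by X.~Chen for the KP-II equation.
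\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Novikov--Veselov (NV) equation at a fixed energy $E<0$:
\be
\label{nvE}
\text{(NV)}\quad
\begin{cases}
\pa_tv=4\Re\big(4\pa^3v+\pa(vw)-E\,\pa w\big),\qquad \dbar w=-3\pa v,\\
v_{|t=0}=v_0,
\end{cases}
\qquad v(t,z)\in\R .
\ee
Here $z=x_1+ix_2\in\C\simeq\R^2$, $\pa=\frac12(\pa_{x_1}-i\pa_{x_2})$ and $\dbar=\frac12(\pa_{x_1}+i\pa_{x_2})$. We show that one spectral condition on the datum, $\inf\operatorname{spec}(-\Delta+v_0)>E$, decides whether the solution exists for all times and approaches a solution of the linear equation.

\subsection{The Novikov--Veselov equation}

The equation is implicit in work of Manakov \cite{Manakov} and was written down by Veselov and Novikov \cite{VN}. It is a two-dimensional extension of the Korteweg--de Vries equation, attached to the Schr\"odinger equation $(-\Delta+v)\psi=E\psi$ at one energy. The KP-II equation arises from it formally as $E\to-\infty$; see the survey \cite{Grin}. The substitution $v(t,z)=|E|\,q(|E|^{3/2}t,\frac12|E|^{1/2}z)$ turns \eqref{nvE} into
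\be
\label{nv}
\pa_tq=\pa^3q+\dbar^3q-3\pa\big((1+q)W\big)-3\dbar\big((1+q)\ov W\big),\qquad \dbar W=\pa q,
\ee
and turns $-\Delta+v-E$ into a positive multiple of
$$L_q:=-\pa\dbar+1+q .$$
We work with \eqref{nv} from now on.

\medskip
\noindent{\it The linear flow.} Let $e_\eta(z):=e^{\eta z-\bar\eta\bar z}$ for $\eta\in\C$. The Fourier transform $\hat f(\eta):=\frac1\pi\int f\,\ov{e_\eta}$ is unitary on $L^2$, and $W$ is defined by $\widehat W=-(\eta/\bar\eta)\hat q$. The free group is
\be
\label{free}
\widehat{S(t)f}=e^{it\Omega}\hat f,\qquad i\Omega(\eta):=(\eta^3-\bar\eta^3)\big(1+3|\eta|^{-2}\big).
\ee

\noindent{\it Local well-posedness.} We use the following theorem of Kazeykina and Mu\~noz \cite{KM}. Let $s>\frac12$ and let $q_0\in H^s$ be real. Then \eqref{nv}, in Duhamel form, has a solution in $C([-T,T];H^s)$, where $T>0$ depends only on $\|q_0\|_{H^s}$. This solution depends continuously on $q_0$, and it is unique in a Bourgain space which contains $C^1([-T,T];H^{s+3})$. By ``the solution'' we mean its maximal extension. For the local theory at lower regularity, which we do not use, see \cite{AG} at zero energy and the recent preprint \cite{CCR}.

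\subsection{Large time behavior of NV solutions}

The classical conservation laws of NV are not coercive, so the local theory does not lead to global solutions. At zero energy, Taimanov and Tsarev \cite{TT} constructed smooth decaying solutions which blow up in finite time. Global solutions at zero energy were obtained under positivity assumptions on $-\Delta+v_0$ by Perry \cite{Perry} and by Music and Perry \cite{MP}. Nachman, Perry and Tataru \cite{NPT} reached the critical regularity by proving large data scattering for the modified NV system.

Less is known at negative energy. Grinevich and Novikov \cite{GN} showed that regular scattering data of any size produce nonsingular potentials for which $E$ is below the ground state. Kazeykina \cite{Kaz} proved that solutions with smooth, rapidly decaying data are $O(|t|^{-3/4}\log|t|)$ in $L^\infty$, assuming that the scattering data are nonsingular. Kazeykina and Novikov \cite{KN} ruled out exponentially localized solitons. These results do not give a bound in a Sobolev space, a free asymptotic state, or global existence for data in unweighted spaces.

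\subsection{Inverse scattering for the Schr\"odinger operator at fixed energy}

The exponentially growing solutions of $L_q\psi=0$ satisfy a $\dbar$ equation in a spectral variable \cite{GM,GN,Novikov}. At negative energy it is a scalar equation $\dl m=aP\ov m$, where $a$ does not depend on time and $|P|=1$. Grinevich and Novikov \cite{GN} solved it with Vekua's theory of generalized analytic functions \cite{Vekua}. The same type of equation governs the defocusing Davey--Stewartson II equation, for which Nachman, Regev and Tataru \cite{NRT} treated all $a\in L^2$.

It also governs KP-II, for which Chen \cite{Chen} recently proved scattering of large localized data. In that work the similarity principle bounds $m$ in terms of $|a|$ alone, hence uniformly in time, and a nonlinear Plancherel identity turns weak convergence into strong convergence. These two ideas are the basis of the present paper. To use them for NV we have to do without a conserved mass and without a small data scattering theory, both of which enter the proof in \cite{Chen}. We also have to deal with degenerate stationary points of $\Omega$.

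\subsection{Statement of the results}

For $s\ge0$ let $\cH^s$ be the Hilbert space of real functions in $H^s\cap\Hm(\R^2)$, where $\|f\|_{\Hm}:=\||\eta|^{-1/2}\hat f\|_{L^2}$. We call a real $q\in L^2$ {\it subcritical} if $\inf\operatorname{spec}L_q>0$. The subcritical potentials form an open convex subset of $L^2$.

\begin{theorem}[Scattering below the ground state]
\label{thmmain}
Let $s>\frac12$, let $q_0\in\cH^s$, and let $q$ be the solution of \eqref{nv}.
\begin{enumerate}
\item If $q_0$ is subcritical, then $q$ is global and bounded in $\cH^s$, $q(t)$ is subcritical for every $t$, and there is $g\in\cH^s$ such that
\be
\label{scattering}
\lim_{t\to\pm\infty}\|q(t)-S(t)g\|_{\cH^s}=0 .
\ee
\item Conversely, assume that $q$ exists for all $t\ge0$ and that $S(-t)q(t)$ converges in $H^s$ as $t\to+\infty$. Then $q_0$ is subcritical. The same holds for negative times.
\end{enumerate}
\end{theorem}

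\begin{corollary}[Examples]
\label{corexamples}
Let $v_0\in H^s\cap L^p(\R^2)$ be real, with $s>\frac12$ and $1\le p\le\frac43$; for instance, let $v_0$ be a Schwartz function. The solution of \eqref{nvE} is global and scatters exactly for the energies $E<\inf\operatorname{spec}(-\Delta+v_0)$. This condition holds if $v_0\ge E$, and also if $\|v_0\|_{L^2}^2<4|E|$.
\end{corollary}

\begin{proof}
We have $v_0\in L^{4/3}\subset\Hm$, so Theorem \ref{thmmain} applies. The last two assumptions read $q_0\ge-1$ and $\|q_0\|_{L^2}<1$. The essential spectrum of $L_{q_0}$ is $[1,\infty)$. In the first case $L_{q_0}\ge-\pa\dbar$, which excludes eigenvalues in $(-\infty,0]$. In the second case we use Ladyzhenskaya's inequality $\|\varphi\|_{L^4}^2\le\|\varphi\|_{L^2}^2+\|\pa\varphi\|_{L^2}^2$.
\end{proof}

\begin{theorem}[The wave operator]
\label{thmwave}
Let $s>\frac12$. The map $q_0\mapsto g$ of Theorem \ref{thmmain} is a bijection from the set of subcritical potentials in $\cH^s$ onto $\cH^s$. Its inverse $\cW$ maps bounded subsets of $\cH^s$ to bounded subsets of $\cH^s$, and the solution with datum $\cW(g)$ is $q(t)=\cW(S(t)g)$.
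\end{theorem}

\subsection{Comments on the results}

\noindent
1. {\it Large data.} We know of no earlier global existence or scattering theorem for NV at nonzero energy in unweighted Sobolev spaces, even for small data. Compared with \cite{GN,Kaz}, the assumptions concern only the datum, and the spectral assumption is necessary as well as sufficient.

\medskip
\noindent
2. {\it The scattering state and a nonlinear Plancherel identity.} The function $\hat g$ is the scattering transform of $q_0$, written in the frequency variable. For $\omega$ on the unit circle $\T$, the equation $L_q\psi=0$ has a positive solution $\psi=e^{2\Re(\omega z)+h_\omega}$. For a dense set of states $g$ we prove that
\be
\label{plancherel}
\int_\T\|\pa h_\omega\|_{L^2}^2\,d\omega=\|g\|_*^2,\qquad\mbox{where}\quad \|g\|_*^2:=\int_\C\frac{|\hat g(\eta)|^2}{|\eta|\sqrt{|\eta|^2+4}}\,dA(\eta)
\ee
and $d\omega$ is the normalized arc length. This conserved quantity takes the place of the mass.

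\medskip
\noindent
3. {\it The conditions.} The space $\Hm$ is dictated by the low frequency weight in \eqref{plancherel}. It is the isotropic counterpart of the critical space of Hadac, Herr and Koch \cite{HHK} for KP-II. The restriction $s>\frac12$ comes from the local theory. Sections \ref{sectiondbar}--\ref{sectionuniform} are valid for every $s>0$.

\medskip
\noindent
4. {\it Data without scattering.} Theorem \ref{thmmain} (ii) says that data which are not subcritical do not scatter. We do not decide whether their solutions blow up. We also do not address global existence for data in $H^s\setminus\Hm$.

\subsection{Strategy of the proof}

\step1 {\it A bound independent of the phase.} For $g\in\cH^s$ the coefficient $a$ is only square integrable, and $m$ may be unbounded. The similarity principle still gives bounds in $L^p$ of the spectral variable which depend only on $\|a\|_{L^2}$ (Lemma \ref{lemmaL2}).

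\step2 {\it Compactly supported coefficients.} Smooth coefficients with compact support give smooth solutions of NV. We obtain \eqref{plancherel} by computing a flux at spatial infinity (Proposition \ref{propplancherel}).

\step3 {\it The direct problem.} For compactly supported subcritical potentials, the Plancherel identity and the bootstrap of \cite{Chen} show that the scattering transform is nonsingular. At high frequency, $g-q$ is smoother than $q$ (Proposition \ref{prophigh}).

\step4 {\it Convexity.} The left-hand side of \eqref{plancherel} is a convex function of $q$. Its expansion for small $q$ therefore gives upper and lower bounds for large $q$ (Proposition \ref{propconvex}).

\step5 {\it A local reconstruction formula.} We express the part of $q-g$ at frequency $N$ through the values of $m$ on one annulus of the spectral plane. The result is controlled by norms of free waves which decay in time (Proposition \ref{proplocal}). This replaces the wave packets of \cite{Chen} and requires no analysis of stationary points. It gives uniform bounds and scattering in $H^s$. Identity \eqref{plancherel} then upgrades the convergence to $\Hm$.

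\medskip
Sections \ref{sectiondbar} to \ref{sectionuniform} carry out these five steps in order. The theorems are proved in Section \ref{sectionproof}.

\vskip 0.3cm
\noindent{\bf Notations}. Subscripts on $\lesssim$ indicate parameters on which the constant may depend, and $\jb\la:=(1+|\la|^2)^{1/2}$. The symbols $\pa,\dbar$ act on $z$, $\dl$ acts on the spectral variable, and $\nabla^\alpha$ is a partial derivative in $(x_1,x_2)$. Lebesgue measure in the spectral and frequency planes is $dA$. Integrals written without a measure are taken in $z$ over $\R^2$, and $\jb{f_1,f_2}:=\int f_1f_2$. In $L^r_zL^p_\la$ the inner norm is the one in $\la$. For $2<p<\infty$ we put $\frac1{p_*}:=\frac12+\frac1p$. The Cauchy transform and the Riesz potential are
$$\cC f(\la):=\frac1\pi\int\frac{f(l)}{\la-l}\,dA(l),\qquad \cI f(\la):=\frac1\pi\int\frac{f(l)}{|\la-l|}\,dA(l),$$
and $\ov\cC f:=\ov{\cC\bar f}$. They map $L^{p_*}$ into $L^p$. For $N\in2^{\mathbb Z}$, $\Pi_N$ is a smooth Littlewood--Paley projection to $\frac N2\le|\eta|\le2N$. Finally, $\cS$ is the set of real $g$ with $\hat g\in C^\infty_c(\C\setminus\{0\})$. Both $\cS$ and the real functions of $C^\infty_c$ are dense in $\cH^s$.

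\section{The scalar \texorpdfstring{$\bar\partial$}{dbar} problem}
\label{sectiondbar}

\subsection{The spectral variable}

For $\la\in\C\setminus\{0\}$ let
$$\theta:=\la z+\frac{\bar z}\la,\qquad \zeta(\la):=\frac1{\bar\la}-\la,\qquad P(\la,z):=e^{\bar\theta-\theta}=e_{\zeta(\la)}(z).$$
The map $\zeta$ sends each of the regions $\{|\la|>1\}$ and $\{0<|\la|<1\}$ diffeomorphically onto $\C\setminus\{0\}$, with Jacobian $J(\la)=|1-|\la|^{-4}|$. It is $2$-Lipschitz on the first region, and $\zeta(-1/\bar\la)=\zeta(\la)=-\zeta(-\la)$.

The function $\psi=e^\theta m$ solves $L_q\psi=0$ if and only if
\be
\label{schr}
D_\la m=qm,\qquad D_\la:=\pa\dbar+\la\dbar+\la^{-1}\pa .
\ee
The symbol $D(\la,\eta)=(\la+\eta)(\la^{-1}-\bar\eta)-1$ of $D_\la$ satisfies
\be
\label{symmetries}
\ov{D(\la,\eta)}=D(\la,\zeta(\la)-\eta)=D(1/\bar\la,-\eta),\qquad D(-\la,-\eta)=D(\la,\eta).
\ee
For $|l|>1$ and $l':=-1/\bar l$ we have $D(\la,\zeta(l))=-\la^{-1}\ov{\zeta(l)}\,(\la-l)(\la-l')$, hence
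\be
\label{fractions}
\frac1{D(\la,\zeta(l))}=\frac1{|l|^2-|l|^{-2}}\Big(\frac l{\la-l}-\frac{l'}{\la-l'}\Big).
\ee
Let $G_\la$ be the Fourier multiplier with the locally integrable symbol $D(\la,\cdot)^{-1}$. By \eqref{fractions} and the substitution $\eta=\zeta(l)$,
\be
\label{green}
G_\la f=\cC(a_fP)(\la),\qquad\mbox{where}\quad a_f(\la):=\frac{\sgn(|\la|-1)}{\bar\la}\,\hat f(\zeta(\la)).
\ee
The same substitution gives
\be
\label{norms}
\int_{|\la|>1}|a_f|^2\,dA=\int_{|\la|<1}|a_f|^2\,dA=\|f\|_*^2,\qquad \|\jb\la a_f\|_{L^2}\sim\|f\|_{\cH^0} .
\ee
Note also that $\|f\|_*\lesssim\|f\|_{\Hm}\lesssim\|f\|_*+\|f\|_{L^2}$.

\subsection{The \texorpdfstring{$\bar\partial$}{dbar} equation with complex conjugation}

For bounded coefficients we quote the following statement from \cite[Lemmas 2.2 and 8.1]{Chen}.

\begin{lemma}[Bounded coefficients]
\label{lemmabounded}
Let $b\in L^1\cap L^\infty(\C)$ and $M:=\|\cI|b|\|_{L^\infty}$. For every bounded continuous $F$, the equation $u=F+\cC(b\bar u)$ has a unique bounded continuous solution, and $\|u\|_{L^\infty}\le(1+Me^{2M})\|F\|_{L^\infty}$. If $F=1$, then $e^{-M}\le|u|\le e^M$. A continuous solution of $\dl u=b\bar u$ which tends to zero at infinity is zero.
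\end{lemma}

The next lemma is the version for $b\in L^2$. A uniform bound of this kind was first proved in \cite{NRT}, for $p=4$. The similarity principle with square integrable coefficients, and the use of Muckenhoupt weights in it, appear in \cite{BBC}.

\begin{lemma}[Square integrable coefficients]
\label{lemmaL2}
Let $2<p<\infty$ and $\|b\|_{L^2}\le A$. For every $F\in L^p(\C)$, the equation $u=F+\cC(b\bar u)$ has a unique solution in $L^p$, and $\|u\|_{L^p}\lesssim_{p,A}\|F\|_{L^p}$.
\end{lemma}

\begin{proof}
The real-linear operator $u\mapsto\cC(b\bar u)$ has norm $O(\|b\|_{L^2})$ on $L^p$. It is compact when $b\in C^\infty_c$, hence for every $b\in L^2$. By the Fredholm alternative it suffices to prove the bound for a given solution $u\in L^p$.

Put $w:=u-F$ and $f:=b\bar F\in L^{p_*}$. Then $\dl w=\tilde bw+f$, where $\tilde b:=b\bar w/w$ on $\{w\neq0\}$ and $\tilde b:=0$ elsewhere. Let $\sigma$ solve $\dl\sigma=\tilde b$ with $\|\nabla\sigma\|_{L^2}\lesssim A$, and denote by $\sigma_B$ its mean on a disc $B$. Trudinger's inequality \cite{Trudinger} gives
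\be
\label{trudinger}
\frac1{|B|}\int_Be^{c|\sigma-\sigma_B|}\,dA\lesssim_{c,A}1\qquad\mbox{for every disc $B$ and every $c>0$}.
\ee
Hence, for $\varpi:=|e^\sigma|$, the product of the $L^p$ mean of $\varpi$ and the $L^{(p_*)'}$ mean of $\varpi^{-1}$ is bounded uniformly over all discs. Under this condition the theorem of Muckenhoupt and Wheeden \cite{MW} states that $\|\varpi\,\cI(|f|/\varpi)\|_{L^p}\lesssim_{p,A}\|f\|_{L^{p_*}}$. Thus $w':=e^\sigma\cC(e^{-\sigma}f)$ satisfies the required bound.

It remains to see that $w=w'$. The function $H:=e^{-\sigma}(w-w')$ is entire, by the product rule and Weyl's lemma. The mean of $\sigma$ on $\{|\la|<R\}$ is $O(\sqrt{\log R})$, because $\nabla\sigma\in L^2$. By \eqref{trudinger} and H\"older's inequality, the mean of $|H|$ on this disc is $O(R^{-2/p}e^{C\sqrt{\log R}})$. This tends to zero, so $H=0$.
\end{proof}

For $g\in\cH^0$ we have $a_g\in L^2\cap L^{4/3}$ by \eqref{norms}. By Lemma \ref{lemmaL2}, for each $z$ the equation
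\be
\label{eqm}
m=1+\cC(a_gP\ov m)
\ee
has a unique solution with $m-1\in L^4_\la$. We denote it by $m[g](\la,z)$. The norm $\sup_z\|m[g]-1\|_{L^4_\la}$ is bounded in terms of $\|g\|_{\cH^0}$. If $a_g\in L^1\cap L^\infty$, then $m[g]$ is also the solution given by Lemma \ref{lemmabounded}.

\begin{lemma}[Weak continuity]
\label{lemmaweak}
If $g_n\weakto g$ in $\cH^0$, then $m[g_n]-m[g]\to0$ in $L^4_\la$ for every $z$. Hence $m[g_n]\to m[g]$ in $L^2_{\rm loc}(\C^2)$.
\end{lemma}

\begin{proof}
Let $m:=m[g]$. Subtracting the equations and using Lemma \ref{lemmaL2}, we get $\|m[g_n]-m\|_{L^4}\lesssim\|\cC(a_{g_n-g}P\ov m)\|_{L^4}$. The operator $f\mapsto\cC(fP\ov m/\jb\la)$ is compact from $L^2$ to $L^4$, as one sees by approximating $m/\jb\la$ in $L^4$ by bounded functions with compact support. We apply it to $\jb\la a_{g_n-g}\weakto0$.
\end{proof}

\subsection{Oscillatory Cauchy transforms}

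\begin{lemma}[Bounds in the physical variable]
\label{lemmaosc}
\begin{enumerate}
\item Let $2<p\le r<\infty$ and $\frac1{p_0}=\frac12+\frac1p-\frac1r$. Then
$$\|\cC(fP)\|_{L^r_zL^p_\la}+\|\ov\cC(fP)\|_{L^r_zL^p_\la}\lesssim\|J^{-1/r}f\|_{L^{p_0}} .$$
\item If $p>2$ and $2p<r<\infty$, then $\|\cC(a_gP)\|_{L^r_zL^p_\la}\lesssim\|g\|_{\cH^0}$.
\item As $|t|\to\infty$, $\sup_z|\int Fe^{it\Omega}e_\eta(z)\,dA(\eta)|\to0$, uniformly for $F$ in compact subsets of $L^1(\C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\la$. The substitution $\eta=\zeta(l)$ on each side of $\T$ and the Hausdorff--Young inequality give
$$\|\cC(fP)(\la,\cdot)\|_{L^r_z}^{r'}\lesssim\int\frac{|J^{-1/r}f|^{r'}(l)}{|\la-l|^{r'}}\,dA(l),$$
and likewise for $\ov\cC$. By the Hardy--Littlewood--Sobolev inequality, this convolution maps $L^{p_0/r'}$ into $L^{p/r'}$; note that $p_0>r'$ because $p>2$. This proves (i) with the norm $L^p_\la L^r_z$, which dominates the norm $L^r_zL^p_\la$ since $p\le r$.

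For (ii), let $\frac1u:=\frac1p-\frac1r$. Then $2<u<r$, so $J^{-1/r}\jb\la^{-1}\in L^u$. We conclude by (i), H\"older's inequality and \eqref{norms}.

For (iii), $\Omega$ is real-analytic off the origin and $\Delta\Omega\neq0$ almost everywhere. By density we may assume that $F$ is smooth and supported in a square on which the second derivative of $\Omega$ in one coordinate direction does not vanish. Van der Corput's lemma then gives the bound $C|t|^{-1/2}$.
\end{proof}

\section{The inverse problem}
\label{sectioninverse}

In this section $g\in\cS$, so that $a_g$ is smooth with compact support away from $\T\cup\{0\}$. Then $m[g]$ is holomorphic near $0$ and near $\infty$, and $m[g]=1+m_1\la^{-1}+m_2\la^{-2}+\cdots$ for large $\la$. We define
\be
\label{reconstruction}
\cW(g):=\dbar m_1,\qquad m_1=\frac1\pi\int a_gP\,\ov{m[g]}\,dA .
\ee

\subsection{Compactly supported coefficients}

Parts (i) and (iii) below are the classical construction of \cite{GN}. The proof of (ii) follows \cite[Lemma 3.6]{Chen}.

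\begin{proposition}[NV for compactly supported coefficients]
\label{propsmooth}
Let $g\in\cS$, $a:=a_g$, $m:=m[g]$ and $q:=\cW(g)$.
\begin{enumerate}
\item The function $q$ is real, \eqref{schr} holds, and $m(\omega,z)>0$ for $\omega\in\T$.
\item Let $h_\omega:=\log m(\omega,\cdot)$. As $|z|\to\infty$,
\be
\label{tails}
\begin{aligned}
m_1&=\frac1\pi\int\frac{|a(l)|^2}{z-\bar z/l^2}\,dA(l)+O(|z|^{-2}),\\
h_\omega&=\frac1\pi\int\frac{|a(l)|^2}{(\omega-l)(z-\bar z/l^2)}\,dA(l)+O(|z|^{-2}),
\end{aligned}
\ee
and all derivatives of the remainders are $O(|z|^{-2})$. In particular $q$, $\pa h_\omega$ and all their derivatives are $O(\jb z^{-2})$.
\item The function $t\mapsto\cW(S(t)g)$ belongs to $C^1(\R;H^k)$ for every $k$ and solves \eqref{nv}.
\end{enumerate}
\end{proposition}

\begin{proof}
Applying Lemma \ref{lemmabounded} to difference quotients, we see that $m[S(t)g]$ is smooth in $(t,z)$ with bounded derivatives. The same lemma shows that it does not vanish.

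\step1 Symmetries. Let $n$ be any bounded solution of $\dl n=aP\bar n$, and $F(\la):=n(\la)m(-\la)$. Put $\beta:=\hat g\circ\zeta$. Since $\beta P$ is conjugated under $\la\mapsto-\la$,
$$\frac{\dl F}\la=\frac{2\sgn(|\la|-1)}{|\la|^2}\,\Re\big(\beta(\la)P(\la)\,\ov{n(\la)}\,m(-\la)\big).$$
The integral of the left-hand side is $\pi(F(\infty)-F(0))$. Therefore
\be
\label{reality}
n(\infty)-n(0)m(0)\in\R .
\ee
With $n=m$ we find $m(0)^2\in\R$. The same is true for $m[\tau g](0)$, $0\le\tau\le1$, which is continuous in $\tau$, never zero, and equal to $1$ at $\tau=0$. Hence $m(0)>0$.

A direct computation shows that $m^*(\la):=\ov{m(1/\bar\la)}$ solves the same $\dbar$ equation as $m$. By uniqueness, $m^*=m(0)m$. On $\T$ we have $m^*=\ov m\neq0$, so $m(0)=1$ and $m^*=m$. Thus $m$ is real on $\T$, and it is positive there by continuity in $\tau$.

\step2 Proof of (i). The function $\psi=e^\theta m$ solves $\dl\psi=a\bar\psi$. This equation is preserved by real differential operators which do not depend on $\la$. Hence $n:=D_\la m$ solves $\dl n=aP\bar n$. It is bounded, with $n(\infty)=q$ and, since $n^*=n$, with $n(0)=\bar q$. By \eqref{reality}, $q$ is real. Then $n-qm$ solves the same equation and vanishes at infinity, so it is zero.

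The coefficient of $\la^{-1}$ in \eqref{schr} gives $\dbar(m_2+\pa m_1-\frac12m_1^2)=0$. By Liouville's theorem,
\be
\label{m2}
\pa\big(m_2+\pa m_1-\tfrac12m_1^2\big)=0 .
\ee

\step3 Proof of (ii). We have $\dl P=\Gamma P$ with $\Gamma:=\bar z-z/\bar\la^2$, and $|\Gamma|\gtrsim|z|$ on $\supp a$. Let $F(\la,z)$ be smooth and supported in $\la\in\supp a$, and let $F$ and all its derivatives be $O(|z|^{-1})$. Since
$$\cC(PF)=PF/\Gamma-\cC\big(P\,\dl(F/\Gamma)\big),$$
the function $\cC(PF)$ and all its derivatives in $z$ are $O(|z|^{-2})$. The same holds for $\int PF\,dA$. Now let
$$m_{\rm app}:=1+\frac{aP}\Gamma+\cC\Big(\frac{|a|^2}{\ov\Gamma}\Big).$$
Then $\dl m_{\rm app}-aP\ov{m_{\rm app}}=PF$ with $F=\dl(a/\Gamma)-a\,\ov{\cC(|a|^2/\ov\Gamma)}$, which is of the above type. Lemma \ref{lemmabounded} gives $m-m_{\rm app}=O(|z|^{-2})$, and by induction the same bound for all derivatives in $z$. We obtain \eqref{tails} by inserting this in \eqref{reconstruction} and by evaluating at $\la=\omega$.

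\step4 Proof of (iii). Now let $m:=m[S(t)g]$, $q:=\dbar m_1$, $W:=\pa m_1$ and $\Theta:=\theta+t(\la^3+\la^{-3})$. By \eqref{free}, $a_{S(t)g}P=a_ge^{\ov\Theta-\Theta}$, so $\psi:=e^\Theta m$ solves $\dl\psi=a_g\bar\psi$. Consider the real operator
$$\mathcal A:=\pa_t-\pa^3-\dbar^3+3W\pa+3\ov W\dbar .$$
The function $n:=e^{-\Theta}\mathcal A\psi$ solves the same $\dbar$ equation as $m$, and $n^*=n$. As $\la\to\infty$,
$$n=3\la(W-\pa m_1)-3\big(\pa m_2+\pa^2m_1-Wm_1\big)+O(\la^{-1})=O(\la^{-1}),$$
by \eqref{m2}. Hence $\mathcal A\psi=0$. We apply $\pa\dbar$ to this identity and use $\pa\dbar\psi=(1+q)\psi$ and $\dbar W=\pa q$. The terms with derivatives of $\psi$ cancel, and what remains is \eqref{nv} multiplied by $\psi\neq0$. The bounds of Step 3 are locally uniform in $t$. They show that $q$ and $W$ belong to $C(\R;H^k)$ for every $k$, and so does $\pa_tq$ by the equation.
\end{proof}

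\subsection{The nonlinear Plancherel identity}

For $\la=\omega\in\T$, equation \eqref{schr} becomes
\be
\label{miura}
q=D_\omega h_\omega+|\pa h_\omega|^2 .
\ee
This is the Miura map of \cite{Bogdanov,Perry} on a constant background.

\begin{proposition}[Nonlinear Plancherel identity]
\label{propplancherel}
Identity \eqref{plancherel} holds for every $g\in\cS$.
\end{proposition}

\begin{proof}
By \eqref{miura}, $|\pa h_\omega|^2=\dbar(m_1-\omega h_\omega-\pa h_\omega)-\bar\omega\,\pa h_\omega$. We integrate over $\{|z|<R\}$ and apply Green's formula. For $f_l:=(z-\bar z/l^2)^{-1}$ the residue theorem gives
$$\frac1{2i}\oint_{|z|=R}f_l\,dz=\pi\mathbf 1_{\{|l|>1\}},\qquad -\frac1{2i}\oint_{|z|=R}f_l\,d\bar z=-\pi l^2\mathbf 1_{\{|l|<1\}} .$$
Letting $R\to\infty$ and using \eqref{tails}, we obtain
$$\|\pa h_\omega\|_{L^2}^2=\int_{|l|>1}\frac l{l-\omega}\,|a_g|^2\,dA+\int_{|l|<1}\frac{\bar\omega l^2}{\omega-l}\,|a_g|^2\,dA .$$
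The means in $\omega$ of the two kernels are $1$ and $0$. We conclude by \eqref{norms}.
\end{proof}

\begin{lemma}[A criterion for subcriticality]
\label{lemmasub}
Let $q\in L^2$ be real. Assume that there are $\omega\in\T$ and a real function $h$ with $\pa h\in L^2$ such that
\be
\label{groundstate}
\jb{L_q\varphi,\varphi}\ge\|\pa\varphi-(\omega+\pa h)\varphi\|_{L^2}^2\qquad\mbox{for all real}\ \varphi\in C^\infty_c .
\ee
Then $q$ is subcritical. If $h$ is smooth and $q=D_\omega h+|\pa h|^2$, then \eqref{groundstate} holds with equality.
\end{lemma}

\begin{proof}
The last statement is an integration by parts. By \eqref{groundstate}, $L_q\ge0$. If $q$ is not subcritical, then $0$ is an eigenvalue, since the essential spectrum is $[1,\infty)$. Let $\varphi$ be a real eigenfunction. Inequality \eqref{groundstate} extends to $H^1$ by Fatou's lemma, so $\varphi=ce^{2\Re(\omega z)+h}$ with $c\neq0$. The mean of $h$ on the unit disc centered at $z$ is $O(\log|z|)$. Jensen's inequality on the discs centered at $R\bar\omega$, $R\to\infty$, then contradicts $\varphi\in L^2$.
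\end{proof}

\section{The direct problem}
\label{sectiondirect}

\subsection{Compactly supported potentials}

The link between nonsingular scattering data and energies below the ground state goes back to \cite{GN}. We prove the form of it that we need, using the bootstrap of \cite[Proposition 8.3]{Chen}.

\begin{proposition}[The direct problem for smooth data]
\label{propdirect}
Let $q\in C^\infty_c$ be subcritical. There is $g\in\bigcap_s\cH^s$ such that $m:=m[g]$ is bounded, is positive on $\T$, and satisfies
\be
\label{direct}
m=1+G_\la(qm),\qquad \hat g(\zeta(\la))=\widehat{qm}(\zeta(\la)),
\ee
the second identity for $\la\notin\T$. Moreover,
\be
\label{trace}
\cE(q):=\int_\T\cE_\omega(q)\,d\omega=\|g\|_*^2,\qquad\mbox{where}\quad\cE_\omega(q):=-\int q\,\big(m(\omega,\cdot)-1\big).
\ee
\end{proposition}

\begin{proof}
\step1 The Green operator. Let $B$ be a closed disc containing $\supp q$, and consider $\cG_\la:=e^\theta G_\la e^{-\theta}$ on functions supported in $B$. By \eqref{symmetries}, $\cG_\la$ has a real kernel, $\cG_{1/\bar\la}=\cG_\la$, and $\cG_{-\la}$ is the transpose of $\cG_\la$. By \eqref{green}, $\cG_\la f$ is continuous in $\la\neq0$, and in the sense of distributions
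\be
\label{dbargreen}
\dl\,\cG_\la f=\frac{\sgn(|\la|-1)}{\pi\bar\la}\,e^{\bar\theta}\int e^{-\bar\theta}f .
\ee
Since the kernel is real, its holomorphic derivative in $\la$ is the conjugate of its $\dbar$ derivative. Thus the operator $\cG_\la q$ on $C(B)$ is locally Lipschitz in $\la$, and $C^1$ off $\T$. It is compact by elliptic regularity.

For $\omega\in\T$ we have $\cG_\omega=-(1-\pa\dbar)^{-1}$. In other words, $G_\omega$ has the kernel
\be
\label{bessel}
-\tfrac2\pi K_0(2|z|)\,e^{-2\Re(\omega z)},
\ee
where $K_0$ is the modified Bessel function. Indeed, both operators give a solution of $D_\omega u=f$ which vanishes at infinity, and $D(\omega,\cdot)$ vanishes only at the origin.

By \eqref{green}, $\|G_\la f\|_{L^\infty}\le\cI|a_f|(\la)\lesssim|\la|^{-1/2}\|f\|_{L^1\cap L^2}$ for $|\la|\ge1$. Here we used $|a_f(l)|\le\|f\|_{L^1}/|l|$ on $\{|l-\la|<1\}$, and \eqref{norms} with the Cauchy--Schwarz inequality elsewhere. Fix $R_0$ such that $G_\la q$ has norm at most $\frac12$ on $L^\infty$ for $|\la|\ge R_0$.

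\step2 The $\dbar$ equation. Assume for now that $R_\la:=(I-\cG_\la q)^{-1}$ exists on $C(B)$ for all $\la\neq0$. Put $\psi:=R_\la e^\theta$ and $m:=e^{-\theta}\psi$, and extend $m$ to all $z$ by $m=1+G_\la(qm)$. Let
$$\beta(\la):=\frac1\pi\int e^{-\bar\theta}q\,R_\la e^\theta=\widehat{qm}(\zeta(\la)).$$
The symmetries of Step 1 give $\beta(1/\bar\la)=\ov{\beta(\la)}$ and $\beta(-1/\bar\la)=\beta(\la)$. Hence $\beta=\hat g\circ\zeta$ for a real function $g$. For $|\la|\ge R_0$, differentiating the equation of $m$ shows that all derivatives of $m$ in $z$ are bounded uniformly in $\la$. So $\hat g$ is bounded and rapidly decaying, and $a_g\in L^1\cap L^\infty$.

By \eqref{dbargreen} and $R_\la e^{\bar\theta}=\bar\psi$, we have $\dl\psi=a_g\bar\psi$. Since $m\to1$ as $\la\to0$ and as $\la\to\infty$, $m$ solves \eqref{eqm}, and $m=m[g]$. On $\T$ the function $m$ is real, does not vanish, and tends to $1$ as $z\to\infty$, so it is positive. Finally, we multiply \eqref{eqm} by $q$ and integrate:
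$$\cE_\omega(q)=\int\frac{\sgn(|l|-1)\,|\beta(l)|^2}{\bar l\,(l-\omega)}\,dA(l).$$
The mean of $(l-\omega)^{-1}$ over $\T$ is $l^{-1}\mathbf 1_{\{|l|>1\}}$, which gives \eqref{trace}.

\step3 Invertibility. Let $I_0$ be the set of $\tau\in[0,1]$ such that the assumption of Step 2 holds for $\tau q$. It contains $0$, and it is open by Step 1. We prove bounds which are uniform in $\tau\in I_0$; below, $a$, $m$, $\psi$ and $R_\la$ refer to $\tau q$.

The operators $L_{\tau q}$ are uniformly positive, and on $\T$ we have $\psi=e^\theta-L_{\tau q}^{-1}(\tau qe^\theta)$. Hence $\cE(\tau q)\le C$, and $\|a\|_{L^2}\le C$ by \eqref{trace}. Outside the annulus $\{R_0^{-1}\le|\la|\le R_0\}$, $a$ is uniformly bounded in $L^1\cap L^\infty$. Splitting the Riesz potential at the distance $(2+\|a\|_{L^\infty})^{-1}$ and using the Cauchy--Schwarz inequality, we get
$$M:=\|\cI|a|\|_{L^\infty}\le C\big(\log(2+\|a\|_{L^\infty})\big)^{1/2}.$$
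On the other hand, \eqref{direct} and Lemma \ref{lemmabounded} give $\|a\|_{L^\infty}\le Ce^M$. Therefore $M\le C$ and $|m|\le C$.

By \eqref{dbargreen}, the radial derivative $\dot\cG_\la$ of $\cG_\la$ takes values in the span of $e^\theta$ and $e^{\bar\theta}$, which $R_\la$ maps to $\psi$ and $\bar\psi$. Hence, for $1<|\la|\le R_0$,
$$\|\dot R_\la\|=\|R_\la\dot\cG_\la\,\tau q\,R_\la\|\le C\|R_\la\| .$$
Gronwall's lemma, started at $|\la|=R_0$, bounds $R_\la$ uniformly on $\{1\le|\la|\le R_0\}$. Thus $I_0$ is closed, and $I_0=[0,1]$.
\end{proof}

\subsection{The Born expansion at high frequency}

\begin{proposition}[High frequencies]
\label{prophigh}
Let $s>0$ and let $k$ be its integer part. Let $q$ and $g$ be as in Proposition \ref{propdirect}, with $\|q\|_{\cH^s}\le A$. There is $N_0=N_0(A)$ such that $\|\Pi_N(g-q)\|_{L^2}\lesssim_{s,A}N^{-k-1}$ for $N\ge N_0$.
\end{proposition}

\begin{proof}
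\step1 Bounds for $G_\la$. Let $|\la|\sim N$ be large and $\zeta:=\zeta(\la)$. We claim that
\be
\label{symbolhigh}
|D(\la,\eta)|\gtrsim N\min(|\eta|,|\eta-\zeta|).
\ee
After a rotation $\la>0$, and for $\eta=\eta_1+i\eta_2$ we have $\Re D=-\eta_1(\eta_1-\zeta)-\eta_2^2$ and $\Im D=(\la+\la^{-1})\eta_2$. If $|\eta_2|$ is at least a quarter of the minimum in \eqref{symbolhigh}, we use the imaginary part. Otherwise we use the real part.

We split the frequency plane according to which of the points $0$ and $\zeta$ is closer. The embedding $\dot H^{1/2}\subset L^4$, applied to each piece after a modulation, gives $\|f\|_{L^4}^2\lesssim N^{-1}\int|D||\hat f|^2\,dA$. By duality,
\be
\label{G43}
\|G_\la f\|_{L^4}\lesssim N^{-1}\|f\|_{L^{4/3}} .
\ee
Using the Hausdorff--Young inequality on the second piece instead, we obtain
\be
\label{GF}
\begin{gathered}
\sum_{j\le k}\|G_\la\pa^jq\|_{L^4}\lesssim\frac{F(\zeta)}N,\\
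F(\zeta):=\sum_{j\le k}\Big(\|\pa^jq\|_{\Hm}+\Big\|\frac{\eta^j\hat q(\eta)}{\eta-\zeta}\Big\|_{L^{4/3}_\eta}\Big).
\end{gathered}
\ee
By the Hardy--Littlewood--Sobolev inequality, the last norm is bounded in $L^4_\zeta$ by $C\|q\|_{H^k}$. Hence $\|F^2\|_{L^2(|\zeta|\sim N)}\lesssim_AN$. Since $|D(\la,\zeta-\eta)|=|D(\la,\eta)|$, the bound \eqref{GF} also holds for $G_{-\la}(\ov{e_\zeta}\,\pa^jq)$.

\step2 The expansion. By \eqref{G43}, $G_\la q$ has norm at most $\frac12$ on $L^4$ for $N\ge N_0(A)$. Differentiating $m-1=G_\la q+G_\la(q(m-1))$, we get by induction on $j\le k$
$$\|\pa^j(m-1)\|_{L^4}+\|\pa^j(q(m-1))\|_{L^{4/3}}\lesssim_AN^{-1}F(\zeta).$$
By \eqref{direct}, $\hat g(\zeta)-\hat q(\zeta)=B_2+B_3$, where $B_2$ and $B_3$ are the Fourier transforms at $\zeta$ of $qG_\la q$ and of $qG_\la(q(m-1))$. The transpose of $G_\la$ is $G_{-\la}$, so Leibniz's rule gives
$$|\zeta|^k|B_3|\lesssim\sum_{j\le k}\big\|G_{-\la}(\ov{e_\zeta}\,\pa^{k-j}q)\big\|_{L^4}\|\pa^j(q(m-1))\|_{L^{4/3}}\lesssim_AN^{-2}F(\zeta)^2 .$$
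Thus $\|B_3\|_{L^2(|\zeta|\sim N)}\lesssim_AN^{-k-1}$. By \eqref{symbolhigh},
$$|B_2|\lesssim\frac1N\int_{|\eta|\le|\zeta-\eta|}|\hat q(\zeta-\eta)|\,\frac{|\hat q(\eta)|}{|\eta|}\,dA(\eta).$$
Here $|\zeta-\eta|\gtrsim N$, and $\|\hat q/\eta\|_{L^1}\lesssim_sA$ because $s>0$. Young's inequality gives the same bound for $B_2$.
\end{proof}

\section{Positive solutions and convexity}
\label{sectionconvex}

\subsection{Small potentials}

Let $X:=L^6\cap\dot H^1(\R^2)$, and let $\|q\|_\mult$ be the norm of multiplication by $q$ from $X$ to its dual $X^*$. Norms weighted by the symbol, and averaging in the spectral parameter, are used below as in Haberman and Tataru \cite{HT}.

\begin{lemma}[The Green operator on the circle]
\label{lemmaX}
The operators $G_\omega:X^*\to X$, $\omega\in\T$, are uniformly bounded, and
\begin{gather}
\label{average}
\int_\T\|\pa G_\omega q\|_{L^2}^2\,d\omega=\|q\|_*^2,\qquad \int_\T\|G_\omega q\|_X^2\,d\omega\lesssim\|q\|_*^2,\\
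\label{product}
\|qf\|_{X^*}\lesssim\|q\|_{\Hm}\|f\|_{L^6}^{1/2}\|f\|_X^{1/2} .
\end{gather}
In particular $\|q\|_\mult\lesssim\|q\|_{\Hm}$.
\end{lemma}

\begin{proof}
We have $D:=D(\omega,\eta)=-|\eta|^2+2i\Im(\bar\omega\eta)$. The set where $|\eta|\sim N$ and $|D|\sim2^jN^2$, $j\ge0$, has area $O(2^jN^3)$. A function with Fourier support in it satisfies $\|f\|_{L^6}\lesssim2^{j/3}N\|f\|_{L^2}$. We sum in $j$ by the Cauchy--Schwarz inequality, using $\frac25>\frac13$, and in $N$ by the Littlewood--Paley inequality:
\be
\label{embedding}
\|f\|_X^2\lesssim\int|\eta|^{2/5}|D|^{4/5}|\hat f|^2\,dA\le\int|D||\hat f|^2\,dA .
\ee
This inequality and its dual show that $G_\omega$ is bounded. Both claims in \eqref{average} follow from Plancherel's theorem, \eqref{embedding} and
$$\int_\T\frac{|\eta|^2}{|D|^2}\,d\omega=\frac1{|\eta|\sqrt{|\eta|^2+4}},\qquad \int_\T|D|^{-6/5}\,d\omega\lesssim|\eta|^{-7/5}\jb\eta^{-1} .$$
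For \eqref{product} we combine the fractional Leibniz rule \cite{GO},
$$\|f_1f_2\|_{\dot H^{1/2}}\lesssim\|f_1\|_{L^6}\||\nabla|^{1/2}f_2\|_{L^3}+\|f_2\|_{L^6}\||\nabla|^{1/2}f_1\|_{L^3},$$
with the interpolation inequality $\||\nabla|^{1/2}f\|_{L^3}^2\lesssim\|f\|_{L^6}\|\nabla f\|_{L^2}$.
\end{proof}

Fix $c_0>0$ so small that $\|q\|_\mult<c_0$ has two consequences: $G_\omega q$ has norm at most $\frac12$ as an operator on $X$, and $q$ is subcritical. The second is possible because $H^1\subset X$. For such a $q$ let
$$T_\omega:=q(I-G_\omega q)^{-1}=(I-qG_\omega)^{-1}q:\ X\to X^*,\qquad \|T_\omega\|\le2\|q\|_\mult .$$
If moreover $q\in C^\infty_c$, then \eqref{direct} gives $q(m-1)=T_\omega(G_\omega q)$ at $\la=\omega$, and therefore
\be
\label{expansion}
\cE_\omega(q)=\|\pa G_\omega q\|_{L^2}^2-\jb{G_{-\omega}q,\,T_\omega(G_\omega q)} .
\ee
The right-hand side is continuous for the norm of $L^{6/5}\cap L^{4/3}\subset X^*\cap\Hm$. We use it to define $\cE_\omega(q)$ and $\cE(q)$ for all real $q\in L^{6/5}\cap L^{4/3}$ with $\|q\|_\mult<c_0$. By \eqref{average},
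\be
\label{small}
\big|\cE(q)-\|q\|_*^2\big|\le C\|q\|_\mult\|q\|_*^2\le\tfrac12\|q\|_*^2,
\ee
after decreasing $c_0$ if necessary.

\subsection{Large potentials}

The next lemma rests on the classical fact that a geometric mean of positive solutions is a supersolution; see \cite{Pinsky}.

\begin{lemma}[Convexity]
\label{lemmaconvex}
For each $\omega\in\T$, $\cE_\omega$ is convex on the set of subcritical potentials in $C^\infty_c$.
\end{lemma}

\begin{proof}
Let $q_\eps:=(1-\eps)q_0+\eps q_1$, and let $\psi_\eps=e^\theta m_\eps>0$ be the solution of Proposition \ref{propdirect} at $\la=\omega$. The function $\Psi:=\psi_0^{1-\eps}\psi_1^\eps$ satisfies $L_{q_\eps}\Psi\ge0$. By \eqref{bessel}, $\psi_\eps-e^\theta$ and $\Psi-e^\theta$ decay exponentially, together with their gradients. Testing $L_{q_\eps}(\Psi-\psi_\eps)\ge0$ against the negative part of $\Psi-\psi_\eps$ and using the subcriticality of $q_\eps$, we obtain $m_\eps\le m_0^{1-\eps}m_1^\eps$. By \eqref{bessel} again, there is $c>0$ such that
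$$m_\eps(-R\bar\omega)=1-cR^{-1/2}\Big(\int q_\eps m_\eps+o(1)\Big)\qquad(R\to\infty).$$
Hence $\int q_\eps m_\eps\ge(1-\eps)\int q_0m_0+\eps\int q_1m_1$. Since $\cE_\omega(q)=\int q-\int qm$, this is the claim.
\end{proof}

\begin{proposition}[Bounds from convexity]
\label{propconvex}
\begin{enumerate}
\item If real functions $q_n\in C^\infty_c$ converge in $\cH^0$ to a subcritical potential, then $\limsup_n\cE(q_n)<\infty$.
\item Let $g\in\cS$, $q:=\cW(g)$ and $0<\eps<1$. Let $u$ be a real Schwartz function such that $\|u\|_\mult<c_0$ and $\|(1-\eps)u+\eps q\|_\mult<c_0$. Then
\be
\label{convexineq}
\cE\big((1-\eps)u+\eps q\big)\le(1-\eps)\cE(u)+\eps\|g\|_*^2 .
\ee
\item For $g\in\cS$ and $q:=\cW(g)$, $\|q\|_{\Hm}\lesssim1+\|g\|_*^2+\|q\|_{L^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), choose $\eps>0$ such that $q_n/(1-\eps)$ is subcritical for large $n$. Then choose such an index $n_0$ with $\|q_n-q_{n_0}\|_\mult<\eps c_0$ for all $n\ge n_0$. By Lemma \ref{lemmaconvex},
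$$\cE(q_n)\le(1-\eps)\,\cE\Big(\frac{q_{n_0}}{1-\eps}\Big)+\eps\,\cE\Big(\frac{q_n-q_{n_0}}\eps\Big),$$
and the last term is bounded by \eqref{small}.

For (ii), fix $\omega$ and a real cutoff $\vartheta\in C^\infty_c$ equal to $1$ on the unit disc. Let
$$h^R:=\vartheta(\cdot/R)h_\omega,\qquad u^R:=\vartheta(\cdot/R)u,\qquad q^R:=D_\omega h^R+|\pa h^R|^2\in C^\infty_c .$$
By Lemma \ref{lemmasub}, $q^R$ is subcritical. Its function $m(\omega,\cdot)$ is $e^{h^R}$, because $e^\theta(m-e^{h^R})$ lies in the kernel of $L_{q^R}$ in $H^1$. Hence
$$\cE_\omega(q^R)=\int q^R-\int D_\omega e^{h^R}=\|\pa h^R\|_{L^2}^2 .$$
By \eqref{tails}, $q^R\to q$ in $L^{6/5}\cap L^{4/3}$ and $\pa h^R\to\pa h_\omega$ in $L^2$. We apply Lemma \ref{lemmaconvex} to $u^R$ and $q^R$, let $R\to\infty$, integrate in $\omega$ and use \eqref{plancherel}.

For (iii), take $u=0$ and $\eps:=c(1+\|q\|_{\Hm})^{-1}$ with $c$ small. By \eqref{small} and \eqref{convexineq}, $\frac12\eps\|q\|_*^2\le\|g\|_*^2$. We conclude with $\|q\|_{\Hm}\lesssim\|q\|_*+\|q\|_{L^2}$.
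\end{proof}

\section{Uniform bounds and the wave operator}
\label{sectionuniform}

Fix $s>0$, let $k$ be its integer part, and let $\gamma\in(s-k,1)$. Choose exponents $p>2$ and $r>2p$ with $\frac2p-\frac2r=\gamma$. Let $\chi,\tilde\chi\in C^\infty_c((0,\infty))$ be real, with $\chi=1$ on $[\frac14,4]$ and $\tilde\chi=1$ on $\supp\chi$. We use the cutoffs
$$\chi_N(\la):=\chi(|\zeta(\la)|/N)\mathbf 1_{\{|\la|>1\}},\qquad \tilde\chi_N(\la):=\tilde\chi(|\zeta(\la)|/N)\mathbf 1_{\{|\la|>1\}} .$$
In this section the implicit constants are uniform in $N\ge1$, and they may depend on $N$ when $N<1$. With this convention, $J\sim1$ and $|\la|\sim N$ on the support of $\tilde\chi_N$.

\subsection{The nonlinear remainder at a fixed frequency}

The remainder will be controlled by two expressions which involve $g$ but not $m$:
$$\begin{gathered}
M_N[g](z):=\|\cC(\tilde\chi_Na_gP)\|_{L^r_\la}+N^{-\gamma}\|\cC(a_gP)\|_{L^p_\la},\\
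\cQ_N[g]:=\frac1\pi\,\Pi_N\int\chi_Na_gP\;\ov{\cC(\tilde\chi_Na_gP)}\,dA .
\end{gathered}$$

\begin{lemma}[The free terms]
\label{lemmafree}
The maps $M_N:\cH^0\to L^r$ and $\cQ_N:\cH^0\to L^2$ are continuous, with
\be
\label{freebounds}
\|M_N[g]\|_{L^r}\lesssim N^{-\gamma}\|g\|_{\cH^0},\qquad \|\cQ_N[g]\|_{L^2}\lesssim\|\chi_Na_g\|_{L^2}\|\tilde\chi_Na_g\|_{L^2} .
\ee
For every $g\in\cH^0$, $\|M_N[S(t)g]\|_{L^r}+\|\cQ_N[S(t)g]\|_{L^2}\to0$ as $|t|\to\infty$.
\end{lemma}

\begin{proof}
The bound for $M_N$ follows from Lemma \ref{lemmaosc} (i) and (ii), since $\|\tilde\chi_Na_g\|_{L^2}\lesssim N^{-1}\|g\|_{L^2}$. As $M_N$ is sublinear, it is continuous, and it suffices to prove its decay for $g\in\cS$. In that case the two Cauchy transforms tend to zero uniformly in $(\la,z)$ by Lemma \ref{lemmaosc} (iii). By Lemma \ref{lemmaosc} (i) they remain bounded when all exponents are multiplied by a number slightly less than $1$. Interpolation gives the decay.

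The Fourier transform of $\cQ_N[S(t)g]$ is supported in $\{|\eta|\sim N\}$. At the point $\eta$ it has the form
$$\int F_\eta(\xi)\,e^{it(\Omega(\xi)-\Omega(\xi-\eta))}\,dA(\xi),\qquad |F_\eta(\xi)|\lesssim\frac{|\chi_Na_g(\la)|\,|\tilde\chi_Na_g(l)|}{|\la-l|},$$
where $\zeta(\la)=\xi$ and $\zeta(l)=\xi-\eta$. Since $|\la-l|\ge\frac12|\eta|$, we have $\|F_\eta\|_{L^1}\lesssim N^{-1}\|\chi_Na_g\|_{L^2}\|\tilde\chi_Na_g\|_{L^2}$. This proves the bound and, by bilinearity, the continuity. For fixed $\eta\neq0$ the phase is real-analytic on $\C\setminus\{0,\eta\}$ and not constant, so its gradient vanishes only on a null set. The Riemann--Lebesgue lemma and dominated convergence in $\eta$ give the decay.
\end{proof}

\begin{proposition}[The nonlinear remainder]
\label{proplocal}
Let $g\in\cS$ with $\|g\|_{\cH^k}\le A$, and let $q:=\cW(g)$. For every dyadic $N$,
\be
\label{localdecay}
\|\Pi_N(q-g)\|_{L^2}\lesssim_{A,N}\|\cQ_N[g]\|_{L^2}+(1+\|q\|_{L^2})\|M_N[g]\|_{L^r},
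\ee
and for $N\ge1$,
\be
\label{smoothing}
\|\Pi_N(q-g)\|_{L^2}\lesssim_AN^{-k-\gamma}(1+\|q\|_{H^k}).
\ee
\end{proposition}

\begin{proof}
We write $a:=a_g$ and $n:=m[g]-1$. The constants may depend on $A$.

\step1 Bounds for the eigenfunction. Let $|\alpha|\le k$. Since $\nabla^\alpha(aP)=a_{\nabla^\alpha g}P$,
$$\dl\nabla^\alpha n=aP\,\ov{\nabla^\alpha n}+a_{\nabla^\alpha g}P+\sum_{\alpha'<\alpha}\binom\alpha{\alpha'}a_{\nabla^{\alpha-\alpha'}g}P\,\ov{\nabla^{\alpha'}n},$$
and all these coefficients are bounded in $L^2$. Lemma \ref{lemmaL2} and induction on $\alpha$ give, for every $z$,
$$\|\nabla^\alpha n\|_{L^p_\la}\lesssim\sum_{\alpha'\le\alpha}\|\cC(a_{\nabla^{\alpha'}g}P)\|_{L^p_\la} .$$
The functions $\tilde\chi_N\nabla^\alpha n$ satisfy the same system, with the source $a_{\nabla^\alpha g}P$ replaced by $\tilde\chi_Na_{\nabla^\alpha g}P+(\dl\tilde\chi_N)\nabla^\alpha n$. By H\"older's inequality, $\|(\dl\tilde\chi_N)f\|_{L^{r_*}}\lesssim N^{-\gamma}\|f\|_{L^p}$. Lemma \ref{lemmaL2}, now with the exponent $r$, gives for every $z$
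\be
\label{pointwise}
\|\tilde\chi_N\nabla^\alpha n\|_{L^r_\la}+N^{-\gamma}\|\nabla^\alpha n\|_{L^p_\la}\lesssim\sum_{\alpha'\le\alpha}M_N[\nabla^{\alpha'}g](z).
\ee

\step2 A local reconstruction formula. Let $Z:=n-\cC(aP)$. By \eqref{eqm}, \eqref{green} and \eqref{schr},
$$\dl Z=aP\bar n,\qquad D_\la Z=q-g+qn .$$
Let $\eta=\zeta(l)$ with $|l|>1$ and $\frac N2\le|\eta|\le2N$. For $\la\in\supp\dl\chi_N$ we have $|\la-l|\gtrsim N$ and $|\la+1/\bar l|\gtrsim N$, hence $|D(\la,\eta)|\gtrsim N^2$. For these $\la$, therefore, $\Pi_NZ=G_\la\Pi_N(q-g+qn)$. Moreover $\chi_N(l)=1$ and $\chi_N(-1/\bar l)=0$, so \eqref{fractions} gives
$$-\frac1\pi\int\frac{\dl\chi_N}{D(\la,\eta)}\,dA(\la)=\frac l{|l|^2-|l|^{-2}}=:\varkappa(\eta),\qquad |\varkappa(\eta)|\sim N^{-1} .$$
Denote by $\mathcal K$ the Fourier multiplier with symbol $\varkappa$. Applying $\Pi_N$ to the identity $\int\chi_N\dl Z\,dA=-\int Z\,\dl\chi_N\,dA$, we obtain
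\be
\label{localformula}
\mathcal K\,\Pi_N(q-g)=\frac1\pi\Pi_N\int\chi_NaP\bar n\,dA+\frac1\pi\int G_\la\Pi_N(qn)\,\dl\chi_N\,dA .
\ee

\step3 The first term of \eqref{localformula}. We have $\tilde\chi_Nn=\cC(\tilde\chi_NaP+F)$ with $F:=aP\tilde\chi_N\bar n+n\,\dl\tilde\chi_N$. By \eqref{pointwise}, $\|F\|_{L^{r_*}_\la}\lesssim M_N[g](z)$. The first term thus equals $\cQ_N[g]+\Pi_N\cR_N$, where
$$\cR_N:=\frac1\pi\int\chi_NaP\,\ov{\cC F}\,dA=-\frac1\pi\int\ov F\;\ov\cC(\chi_NaP)\,dA .$$
Let $\frac1{\tilde r}:=\frac12-\frac1r$. Then $\tilde r>2$ is the exponent conjugate to $r_*$, and by Lemma \ref{lemmaosc} (i),
\be
\label{Rbound}
\begin{gathered}
|\cR_N(z)|\lesssim M_N[g](z)\,\|\ov\cC(\chi_NaP)\|_{L^{\tilde r}_\la},\\
\|\ov\cC(\chi_NaP)\|_{L^{\tilde r}_zL^{\tilde r}_\la}\lesssim\|\chi_Na\|_{L^2} .
\end{gathered}
\ee
Hence $\|\cR_N\|_{L^2}\lesssim\|M_N[g]\|_{L^r}\|\chi_Na\|_{L^2}$.

\step4 The second term of \eqref{localformula}. Let $0\le j\le k$. Bernstein's inequality from $L^{r_*}$ to $L^2$ and Leibniz's rule give, for fixed $\la$,
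$$\|\Pi_N(qn)\|_{L^2}\lesssim N^{\frac2r-j}\|q\|_{H^j}\sum_{|\alpha|\le j}\|\nabla^\alpha n\|_{L^r_z} .$$
We have $|\dl\chi_N|\lesssim N^{-1}$, and its support has area $O(N^2)$. By H\"older's inequality in $\la$ and \eqref{pointwise}, the $L^2$ norm of the second term is at most $CN^{-1-j}\|q\|_{H^j}\sum_{|\alpha|\le j}\|M_N[\nabla^\alpha g]\|_{L^r}$. Altogether,
$$\begin{aligned}
\|\Pi_N(q-g)\|_{L^2}&\lesssim N\|\cQ_N[g]\|_{L^2}+N\|\chi_Na\|_{L^2}\|M_N[g]\|_{L^r}\\
&\quad+N^{-j}\|q\|_{H^j}\sum_{|\alpha|\le j}\|M_N[\nabla^\alpha g]\|_{L^r} .
\end{aligned}$$
The choice $j=0$ gives \eqref{localdecay}. The choice $j=k$ gives \eqref{smoothing}, by \eqref{freebounds} and $\|\tilde\chi_Na\|_{L^2}\lesssim N^{-1-k}$.
\end{proof}

\subsection{Square integrable coefficients}

\begin{proposition}[The wave operator]
\label{propwave}
For every $g\in\cH^s$ there is a unique $q\in L^2$ such that $D_\la m[g]=q\,m[g]$ in the sense of distributions on $\{(\la,z):\la\neq0\}$. We denote it by $\cW(g)$. It has the following properties.
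\begin{enumerate}
\item $\cW(g)\in\cH^s$ is subcritical, and its norm is bounded in terms of $\|g\|_{\cH^s}$.
\item $\cW$ is continuous from $\cH^s$ to $H^s$.
\item $\|\cW(S(t)g)-S(t)g\|_{\cH^s}\to0$ as $t\to\pm\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Uniqueness holds because $m[g](\cdot,z)$ is not the zero function for any $z$. For $g\in\cS$ the notation agrees with \eqref{reconstruction}, by Proposition \ref{propsmooth} (i).

\step1 Uniform bounds. Let $g\in\cS$ with $\|g\|_{\cH^s}\le A$, and $q:=\cW(g)$. By \eqref{plancherel} there is $\omega$ with $\|\pa h_\omega\|_{L^2}\le\|g\|_*$. By \eqref{miura}, the part of $q$ with frequencies below $N_0$ is then bounded in $H^k$ by a constant $C(A,N_0)$. Together with \eqref{smoothing}, this gives
$$\|q\|_{H^k}\le C(A,N_0)+C(A)N_0^{-\gamma}\|q\|_{H^k} .$$
The norm $\|q\|_{H^k}$ is finite, so choosing $N_0$ large bounds it in terms of $A$. Fix $s'\in(s,k+\gamma)$. By \eqref{smoothing} and Proposition \ref{propconvex} (iii),
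\be
\label{uniform}
\|\cW(g)-g\|_{\cH^{s'}}\le C(A).
\ee

\step2 Compactness. Let $g_n\in\cS$ converge to $g$ in $\cH^s$, and let $q_n:=\cW(g_n)$. We claim that $(q_n-g_n)$ is precompact in $H^s$. By \eqref{uniform}, its very low and very high frequencies are uniformly small in $H^s$. It therefore suffices to treat the right-hand side of \eqref{localformula} for fixed $N$.

By Lemma \ref{lemmafree}, $\cQ_N[g_n]$ converges in $L^2$ and $M_N[g_n]$ converges in $L^r$. Hence $\delta_R:=\sup_n\|M_N[g_n]\|_{L^r(|z|>R)}\to0$ as $R\to\infty$. By \eqref{Rbound} and \eqref{pointwise},
$$\|\cR_N\|_{L^2(|z|>R)}+\int\|q_n(m[g_n]-1)\|_{L^{r_*}(|z|>R)}\,|\dl\chi_N|\,dA\lesssim_N\delta_R .$$
The operators $\Pi_N$ and $G_\la\Pi_N$, $\la\in\supp\dl\chi_N$, are convolutions with a bounded family of Schwartz functions. So the remaining terms of \eqref{localformula} are bounded in $H^1$ and have uniformly small tails in $L^2$. Rellich's theorem proves the claim.

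By Lemma \ref{lemmaweak}, every limit point $q$ of $(q_n)$ satisfies $D_\la m[g]=q\,m[g]$. Hence $\cW(g)$ exists and $q_n\to\cW(g)$ in $H^s$. Part (ii) follows by a diagonal argument. The bounds \eqref{uniform} and \eqref{localdecay} extend to all $g\in\cH^s$.

Choose $\omega_n$ for $g_n$ as in Step 1. Along a subsequence, $\omega_n\to\omega$, and the functions $\pa h_{\omega_n}$ converge weakly in $L^2$ to $\pa h$ for some real $h$. Inequality \eqref{groundstate} passes to the limit by lower semicontinuity, so $\cW(g)$ is subcritical by Lemma \ref{lemmasub}. This proves (i).

\step3 Convergence in $H^s$. By \eqref{localdecay} and Lemma \ref{lemmafree}, each dyadic piece of $\cW(S(t)g)-S(t)g$ tends to zero in $L^2$. With \eqref{uniform}, this gives convergence to zero in $H^s$.

\step4 Convergence at low frequency. It remains to prove convergence in the norm $\|\cdot\|_*$, whose inner product we denote by $(\cdot,\cdot)_*$. Let $|t_j|\to\infty$. By (ii) and Fatou's lemma we can choose $g_j\in\cS$ with $g_j\to g$ in $\cH^s$ such that $q_j:=\cW(S(t_j)g_j)$ satisfies $\|q_j-\cW(S(t_j)g)\|_{L^2}\to0$ and
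$$\|\cW(S(t_j)g)-S(t_j)g\|_*\le\|q_j-S(t_j)g\|_*+o(1).$$
Let $g'\in\cS$ with $\|g-g'\|_{\cH^0}\le1$, and put $u_j:=S(t_j)g'$ and $d_j:=q_j-u_j$. Then $\|d_j\|_{\Hm}\le C_1$, with $C_1$ independent of $j$ and $g'$. By Step 3,
\be
\label{weaklimit}
(d_j,u_j)_*\longrightarrow(g-g',g')_* .
\ee

We apply \eqref{convexineq} to $f_j:=u_j+\eps d_j=(1-\eps)u_j+\eps q_j$. Write $u_j=\pa U_j$ with $U_j$ a Schwartz function. An integration by parts gives $\|u_j\|_\mult\lesssim\|U_j\|_{L^3}$, which tends to zero by Lemma \ref{lemmaosc} (iii). Thus $\cE(u_j)\to\|g'\|_*^2$ by \eqref{small}. Also $\|f_j\|_\mult\le CC_1\eps<c_0$ if $\eps$ is small and $j$ is large.

In the same way, $G_{\pm\omega}u_j$ is bounded in $X$ and tends to zero in $L^6$, uniformly in $\omega$. By \eqref{product}, $\|f_jG_{\pm\omega}u_j\|_{X^*}\to0$ uniformly in $\omega$. We expand the last term of \eqref{expansion}, for the potential $f_j$, using $G_{\pm\omega}f_j=G_{\pm\omega}u_j+\eps G_{\pm\omega}d_j$. By the two expressions for $T_\omega$ and by \eqref{average}, the three terms which contain $G_{\pm\omega}u_j$ tend to zero in $L^1(d\omega)$. The integral of the fourth is at most $CC_1\eps^3\|d_j\|_*^2$. For $\eps$ small, depending only on $C_1$, we obtain from \eqref{convexineq}
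$$\|u_j+\eps d_j\|_*^2-\tfrac12\eps^2\|d_j\|_*^2\le(1-\eps)\|g'\|_*^2+\eps\|g\|_*^2+o(1).$$
By \eqref{weaklimit}, this reduces to $\frac12\eps\|d_j\|_*^2\le\|g-g'\|_*^2+o(1)$. Letting $g'\to g$, we conclude that $\|q_j-S(t_j)g\|_*\to0$, which completes the proof of (iii).
\end{proof}

\section{Proof of Theorems \ref{thmmain} and \ref{thmwave}}
\label{sectionproof}

Let $s>\frac12$.

\step1 Every subcritical $q_0\in\cH^s$ is in the range of $\cW$. Let real functions $q_n\in C^\infty_c$ converge to $q_0$ in $\cH^s$. They are subcritical for large $n$, and Proposition \ref{propdirect} provides $g_n$ with $D_\la m[g_n]=q_nm[g_n]$. By \eqref{trace} and Proposition \ref{propconvex} (i), $\|g_n\|_*$ is bounded. With Proposition \ref{prophigh}, this shows that $(g_n)$ is bounded in $\cH^s$. Along a subsequence, $g_n\weakto g$ in $\cH^s$. By Lemma \ref{lemmaweak}, $D_\la m[g]=q_0\,m[g]$, that is, $q_0=\cW(g)$.

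\step2 The flow. Let $g\in\cH^s$, and let $g_n\in\cS$ converge to $g$. By Proposition \ref{propsmooth} (iii) and uniqueness, $\cW(S(t)g_n)$ is the solution with datum $\cW(g_n)$. By Proposition \ref{propwave}, these solutions are bounded in $H^s$ uniformly in $n$ and $t$, and for each $t$ they converge in $H^s$ to $\cW(S(t)g)$. We apply the continuous dependence on the data on consecutive time intervals of a fixed length. It shows that the solution with datum $\cW(g)$ is global and equals $\cW(S(t)g)$.

Together with Step 1 and Proposition \ref{propwave} (i) and (iii), this proves Theorem \ref{thmmain} (i). By \eqref{scattering}, $g$ is determined by the solution, so $\cW$ is injective. This proves Theorem \ref{thmwave}.

\step3 Proof of Theorem \ref{thmmain} (ii). Let $S(-t)q(t)\to g$ in $H^s$ as $t\to+\infty$. Since $H^s\subset L^4$, Lemma \ref{lemmaosc} (iii) and density give $\|q(t)\|_{L^4}\to0$. Hence $q(T)$ is subcritical for large $T$. Moreover $qW\in C([0,T];L^2)$, so the low frequency part of $\pa(qW)+\dbar(q\ov W)$ is bounded in $\Hm$ on $[0,T]$. The Duhamel formula then gives $q(T)\in\cH^s$. By part (i), applied to the datum $q(T)$, the solution is subcritical at all times, and in particular at $t=0$. The proof for negative times is the same.\qed

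\end{document}
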